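\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vr}{\mathbf r}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[The $p$-adic Cassels--Swinnerton-Dyer conjecture]
{A counterexample to the $p$-adic Cassels--Swinnerton-Dyer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
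The $p$-adic form of the conjecture of Cassels, Swinnerton-Dyer and Margulis
asserts that every bounded orbit of the full diagonal group on
$(\PGL_2(\R)\times\PGL_2(\Q_p))/\PGL_2(\Z[1/p])$ is compact. It is proved that
this is false for $p=449$. Continuum many bounded non-compact orbits are
constructed explicitly from the real and $p$-adic values of the products
$\prod_{k\ge0}(1\pm\sqrt2\,z^{2^k}+z^{2^{k+1}})$. It follows that there are
transcendental numbers $u\in\R$ and $v\in\Q_p$ for which
$\max(|a|,|b|)\,|au-b|\,|av-b|_p$ is bounded away from zero on the nonzero
integer pairs.
\end{abstract}
\maketitle

\section{Introduction}

Norm forms are the classical examples of products of linear forms which stay
away from zero at integer points. A conjecture going back to Cassels and
Swinnerton-Dyer \cite{CS}, and put in dynamical form by Margulis \cite{Mar},
says that in higher rank there are no others: a bounded orbit of the full
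diagonal group should be compact. For lattices in $\R^3$ this would imply
Littlewood's conjecture. Einsiedler and Kleinbock \cite{EK} showed that the
space which governs the $p$-adic Littlewood conjecture of de Mathan and Teuli\'e
\cite{MT} is the space of $\Z[1/p]$-lattices in $\R^2\times\Q_p^2$. Its compact
orbits come from real quadratic fields in which $p$ splits, see \cite{AGVY}.
Measure rigidity \cite{Lin,EKL,EK} shows that the exceptional sets in these
problems have dimension zero, but it leaves open whether they are empty.
Irregular orbit closures are known \cite{Mau,Sha,Inh}, but those orbits are
unbounded or belong to a proper subgroup of the diagonal group. In this paper we
deal with bounded orbits of the full diagonal group on the space of
$\Z[1/p]$-lattices.

The corresponding Diophantine problem is to find the pairs
$(u,v)\in\R\times\Q_p$ with
\begin{equation}\label{eq:bad}
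\inf_{(a,b)\in\Z^2\setminus\{0\}}\max(|a|,|b|)\cdot|au-b|\cdot|av-b|_p>0 .
\end{equation}
This generalization of the $p$-adic Littlewood problem, and a variant of it, are
studied in \cite{EK,BBEK,BM}. As far as we know, the only known solutions of
\eqref{eq:bad} consist of a real and a $p$-adic root of one quadratic
polynomial. More is known over function fields of positive characteristic. There
the $t$-adic Littlewood conjecture was disproved in characteristic three by
Adiceam, Nesharim and Lunnon \cite{ANL} and in every odd characteristic by Lai
and Sprang \cite{LS}, and bounded non-closed orbits were found by Huang and Shi
\cite{HS}. Like \cite{ANL} we use a substitution tiling of the plane, and like
\cite{LS} a functional equation under $z\mapsto z^2$. We work, however, in
characteristic zero, so that $z$ can be given a numerical value. In one
dimension this kind of specialization is familiar from folded continued
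fractions \cite{PS}. The Hankel determinants and continued fractions of products
similar to ours were studied by Bacher \cite{Bac} and Badziahin \cite{Bad}.

The paper makes three contributions. First, we attach to each product
$\prod_k(1\pm\sqrt2\,z^{2^k}+z^{2^{k+1}})$ a two-dimensional array of reduced
bases, and prove that neighbouring bases are related by only finitely many
matrices. Second, we specialize these arrays and obtain bounded non-compact
diagonal orbits for $p=449$, which disproves the conjecture. Third, we obtain
continuum many transcendental solutions of \eqref{eq:bad}. The method needs an
arithmetic condition on $p$, and we make no claim for the other primes. Nor do
we settle the $p$-adic Littlewood conjecture itself, which concerns $v=0$, or
the variant of \eqref{eq:bad} with $|a|$ in place of $\max(|a|,|b|)$.

Section 2 fixes the notations. Section 3 introduces the trees on which we work.
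Section 4 formulates the conjecture. Section 5 defines frames and good edges and
gives their basic properties. The main results are stated in Section 6 and
proved in Section 7.

\section{Notations}

Put $\zeta=e^{\pi i/4}$, $F=\Q(\zeta)$, $\sqrt2=\zeta+\zeta^{-1}$ and
$\eps=1+\sqrt2$. Then
\begin{equation}\label{eq:eps}
\eps(1+\zeta^3)=\zeta+i .
\end{equation}
The automorphism $\zeta\mapsto-\zeta$ of $F$ is denoted by $\tau$. It fixes $i$
and changes the sign of $\sqrt2$. The group of $n$-th roots of unity is $\mu_n$.
The difference of two distinct elements of $\mu_8$ is a unit of $\Z[\zeta,1/2]$
and has absolute value greater than $3/4$.

For a place $w$ of $F(z)$ over $F$, the completion is $K_w$ and its valuation
ring is $O_w$. Thus $K_0=F((z))$ and $K_\infty=F((z^{-1}))$. The residue of a
matrix $T$ over $O_w$ is written $T(w)$.

The \emph{slope} of a column vector $(c_1,c_2)$ is $c_1/c_2$. Lines are
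identified with their slopes, and invertible matrices are usually taken up to
scalars and written as fractional linear maps. Finally,
$$
j=\begin{pmatrix}0&1-z^4\\1&0\end{pmatrix},\qquad
\Pi_r(z)=1-rz+z^2\quad(r=\pm\sqrt2).
$$
Note that $\Pi_r\Pi_{-r}=1+z^4$.

\section{Trees and directions}

Let $\mathcal T_w$ be the tree of homothety classes of $O_w$-lattices in $K_w^2$
\cite{Ser}. Write $[g]_w$ for the class of $gO_w^2$, and call the class of
$O_w^2$ \emph{standard}. A neighbour of $[g]_w$ is the class of $gL$, where
$L\subset O_w^2$ is the preimage of a line over the residue field. The slope of
this line is the \emph{direction} of the neighbour, or of the edge leading to
it, \emph{read in $g$}.

\begin{lemma}\label{le:change}
Let $g'=gT^{-1}$, where $T\in\GL_2(K_w)$ is scaled so that its entries lie in
$O_w$ and $T(w)\ne0$. Let $e$ be the order of $\det T$ at $w$.
\begin{enumerate}
\item If $e=0$, then $[g']_w=[g]_w$, and the direction $c$ read in $g$ is the
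direction $T(w)c$ read in $g'$.
\item If $e\ge1$, then $[g]_w$ and $[g']_w$ are at distance $e$. The path
between them leaves $[g]_w$ in the direction $\ker T(w)$, read in $g$, and
leaves $[g']_w$ in the direction $\operatorname{im}T(w)$, read in $g'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate. By (1) and the theorem on elementary divisors, part (2)
reduces to the case of diagonal $T$, where it is clear.
\end{proof}

For $w\in\mu_4$, the edge of $\mathcal T_w$ joining the standard vertex to
$[\diag(z-w,1)]_w$ is called the \emph{marked edge} at $w$.

We work in the square complex $\mathcal T=\mathcal T_0\times\mathcal T_\infty$.
An edge of $\mathcal T$ is \emph{horizontal} if it moves in $\mathcal T_0$ and
\emph{vertical} if it moves in $\mathcal T_\infty$. There are two symmetries:
$\tau$, acting on coefficients, and the \emph{inversion}
$$
(P(z),Q(z))\mapsto(z^2P(1/z),Q(1/z)),
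$$
which exchanges horizontal and vertical edges. Both permute the marked edges,
and both permute the standard vertices at the places $w\ne0,\infty$.

The \emph{doubling map} $D_r$ acts on the vertices of $\mathcal T_0$,
$\mathcal T_\infty$ and $\mathcal T$ by
$$
D_r[g(z)]_w=[\diag(\Pi_r^{-1},1)\,g(z^2)]_w\qquad(w=0,\infty).
$$
It sends the ends of an edge to the ends of a path of length two, whose edges we
call the \emph{halves} of the given edge. If the edge has direction $c$ read in
$g$, then its first half has direction $c$ read in $\diag(\Pi_r^{-1},1)g(z^2)$.
The map $D_r$ commutes with the inversion, and $\tau D_r=D_{-r}\tau$.

\section{Bounded orbits}

Let $G=\PGL_2(\R)\times\PGL_2(\Q_p)$, let $\Gamma=\PGL_2(\Z[1/p])$ be embedded
diagonally in $G$, and let $A\cong\R^\times\times\Q_p^\times$ be the group of
pairs of diagonal matrices. A subset of $G/\Gamma$ is \emph{bounded} if its
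closure is compact.

\begin{conj}[$p$-adic Cassels--Swinnerton-Dyer conjecture]\label{conj}
Every bounded $A$-orbit in $G/\Gamma$ is compact.
\end{conj}

For $h=(h_\infty,h_p)\in G$, let $L_1,L_2$ be the linear forms given by the rows
of $h_\infty$, and $L_3,L_4$ those given by the rows of $h_p$.

\begin{lemma}\label{le:forms}
\begin{enumerate}
\item If $Ah\Gamma$ is bounded, then $|L_1L_2|\cdot|L_3L_4|_p$ is bounded away
from zero on $\Z^2\setminus\{0\}$.
\item If $Ah\Gamma$ is compact, then the slope of $\ker L_1$ is algebraic or
infinite.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) With maximum norms, the quantity
$$
\min_{0\ne\xi\in\Z[1/p]^2}
\frac{\|h_\infty\xi\|^2\,\|h_p\xi\|_p^2}{|\det h_\infty|\,|\det h_p|_p}
$$
is a positive continuous function on $G/\Gamma$, so it has a positive lower
bound on the orbit. Hence no $L_k(\xi)$ vanishes, for otherwise $A$ would
contract $\xi$. Now apply the element of $A$ which makes the two coordinates of
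$h\xi$ equal at each place.

(2) The stabilizer of $h\Gamma$ in $A$ is nontrivial, so a nontrivial element of
$\Gamma$ fixes $\ker L_1$.
\end{proof}

\section{Frames and good edges}

\subsection{Regular and split frames}

\begin{definition}
A matrix $g\in\GL_2(F(z))$ is \emph{adapted} if $[g]_w$ is standard for all
$w\notin\{0,\infty,1,-1\}$ and is an end of the marked edge for $w=\pm1$. Its
\emph{marks} are the directions, read in $g$, of the marked edges at
$1,-1,i,-i$, in this order. Let $\va$ be a vertex of $\mathcal T$.
\begin{enumerate}
\item A \emph{regular frame} at $\va$ is an adapted $g$ such that
$\va=([g]_0,[g]_\infty)$, the vertex $[g]_{-1}$ is standard, and the marks are
$(1,\kappa,0,\infty)$ with $\kappa=\pm i$.
\item A \emph{split frame} at $\va$ is an adapted $g$ such that
$\va=([g]_0,[g\diag(z^2,1)]_\infty)$ and all marks are $0$.
\end{enumerate}
The vertex is called \emph{regular} or \emph{split} if it has such a frame. The
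directions of its edges are read in $g$, except that vertical edges at a split
vertex are read in $g\diag(z^2,1)$.
\end{definition}

Let $\mathcal N\subset\PGL_2(F(z))$ be the group of elements which fix the
standard vertex at every $w\ne0,\infty$ and both ends of every marked edge. It
maps regular frames to regular frames.

\begin{pro}\label{pro:unique}
A vertex has at most one regular frame, up to scalars. No vertex is both regular
and split.
\end{pro}
\begin{proof}
Let $g,g'$ be regular frames at the same vertex. Then $[g]_w=[g']_w$ for all
$w\ne1$. So $\det(g^{-1}g')$ has even order at all these places, and therefore
also at $1$, which gives $[g]_1=[g']_1$. Since divisors of degree zero are
principal, $g^{-1}g'$ is a scalar times a constant matrix. That matrix fixes
$1,0,\infty$, so it is scalar. If the vertex also had a split frame $g_0$, the
nontrivial element $g_0\diag(2,1)g_0^{-1}$ of $\mathcal N$ would fix the vertex
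and produce a second regular frame.
\end{proof}

\subsection{Good edges}

Put
$$
\begin{array}{ll}
X_{i}=\{\pm\zeta,\pm\zeta^{-1}\},&\quad Y_{i}=\{1,i,\pm\zeta\},\\[2pt]
X_{-i}=\{1,-i,\pm\zeta^{-1}\},&\quad Y_{-i}=\{\pm\zeta,\pm\zeta^{-1}\}.
\end{array}
$$

\begin{definition}
An edge of $\mathcal T$ is \emph{admissible} at a regular end with marks
$(1,\kappa,0,\infty)$ if it is horizontal with direction in $X_\kappa$, or
vertical with direction in $Y_\kappa$. An edge is \emph{good} if it is
admissible at some regular end. It is then \emph{ordinary} if that direction is
a primitive eighth root of unity, and \emph{special} otherwise.
\end{definition}

All these notions are invariant under $\tau$. They are also invariant under the
inversion. Indeed, the inversion followed by an exchange of the two columns
turns a regular frame into a regular frame, replacing $\kappa$ and each
direction by its reciprocal, and $X_\kappa$ consists of the reciprocals of the
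elements of $Y_{1/\kappa}$. The inversion followed by right multiplication by
$\diag(z^{-2},1)$ preserves split frames and their directions. We therefore
state the next two propositions for vertical edges only.

For a primitive eighth root of unity $y$, let $T_y(z)$ be the matrix of the map
\begin{equation}\label{eq:T}
c\longmapsto
\frac{2y(c-1)+(1+i)(z-1)(c-y)}{2y(c-1)+(1-i)y(z-1)(c-y)} .
\end{equation}
Its determinant is $2y(1-i)(y-i)(1-y)(z-1)$.

\begin{pro}\label{pro:ord}
Let $g$ be the regular frame at $\va$, and let the vertical edge $\va\va'$ be
admissible at $\va$, with direction a primitive eighth root of unity $y$. Then
$gT_y^{-1}$ is a regular frame at $\va'$, and the edge is admissible at $\va'$.
If $\kappa,\kappa'$ belong to $\va,\va'$, then $T_y(0)$ maps $X_\kappa$ onto
$X_{\kappa'}$.
\end{pro}
\begin{proof}
We apply Lemma \ref{le:change}. At $z=1$ the kernel and the image of $T_y$ both
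have slope $1$. So the frame passes to the other end of the marked edge at $1$,
and the mark there is again $1$. At $z=\infty$ the matrix $z^{-1}T_y$ has kernel
$y$ and image $i/y$. So the frame passes to $\va'$, where the edge has direction
$i/y$. At all other places $T_y$ is invertible. We have $T_y(i)0=0$,
$T_y(-i)\infty=\infty$, and
$$
\kappa'=T_y(-1)\kappa=\frac{(\kappa+i)y-(1+i)\kappa}{y\,(i\kappa-1+(1-i)y)} .
$$
If $\kappa=-i$, then $\kappa'=-y^{-2}$. If $\kappa=i$, then $y^2=i$ and
$\kappa'=-i$. Substitution in \eqref{eq:T} also gives
$$
T_y(0):\quad 1\mapsto i/y,\qquad -i\mapsto-i/y,\qquad y\mapsto1,\qquad
-y\mapsto-i .
$$

If $y=\pm\zeta^{-1}$, then $\kappa=\kappa'=-i$ and $i/y=-y$, so $T_y(0)$
permutes $X_{-i}$. If $y=\pm\zeta$, then $\kappa'=-\kappa$ and $i/y=y$. In this
case $T_y(0)$ also exchanges $\zeta^{-1}$ and $-\zeta^{-1}$. For $y=\zeta$ this
is seen from
$$
T_\zeta(0)c=\frac{\zeta c-\eps}{\zeta(\eps\zeta c-1)},
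$$
and for $y=-\zeta$ it follows by applying $\tau$. So $T_y(0)$ exchanges $X_i$
and $X_{-i}$. In both cases $i/y\in Y_{\kappa'}$.
\end{proof}

\begin{pro}\label{pro:spec}
A vertical edge is good and special if and only if it has a split end at which
its direction is neither $0$ nor $\infty$. For such an edge, the change of frame
takes the horizontal directions in $X_i$ at the regular end to directions other
than $0,\infty$ at the split end.
\end{pro}
\begin{proof}
Let $g$ be a split frame, with slope coordinate $f$, and take a vertical edge
whose direction is neither $0$ nor $\infty$. Multiplying $f$ by a constant, we
may assume that the direction is $1$. Put $(\eta,\lambda)=(1,1)$ if $[g]_{-1}$
is standard, and $(\eta,\lambda)=(-1,i)$ if not. Change the frame by
\begin{equation}\label{eq:S}
\beta=\frac{f}{z-\eta}-z,\qquad c=\lambda\,\frac{\beta+i}{\beta-i}.
\end{equation}
The first map has determinant $z-\eta$. At $\eta$ it has kernel $0$ and image
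$\infty$, so the new frame is adapted and is standard at $-1$. At $\infty$, as a
map of $f/z^2$, it has kernel $1$ and image $\infty$, and $e=1$ in Lemma
\ref{le:change}. So the new frame lies at the other end of our edge. In the
coordinate $\beta$, the edge has direction $\infty$, the mark at $\eta$ is
$\infty$, and the mark at any other $w\in\mu_4$ is $-w$. In the coordinate $c$,
the marks are $(1,i,0,\infty)$ and the edge has direction $\lambda$. Hence the
edge is good and special.

Conversely, a special vertical edge has $\kappa=i$ and direction
$\lambda\in\{1,i\}$ at its regular end. The inverse of \eqref{eq:S} then gives a
split frame at the other end, in which the edge has direction $1$. Finally, at
$z=0$ the values $f=0,\infty$ correspond to $c=-\lambda,\lambda$, and these are
not in $X_i$.
\end{proof}

Thus a good edge is admissible at each of its regular ends. It is ordinary if
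both ends are regular, and otherwise it joins a regular vertex to a split one.

\section{Main Results}

\subsection{Flats with good edges--I}

For a sequence $\vr=(r_0,r_1,\dots)$ with $r_k=\pm\sqrt2$, put
$$
\Theta(z)=\Theta_{\vr}(z)=\prod_{k\ge0}\Pi_{r_k}(z^{2^k}),
$$
$$
E_0(z)=\begin{pmatrix}\Theta(z)&-1\\ \Theta(z)&1\end{pmatrix},\qquad
E_\infty(z)=\begin{pmatrix}\Theta(1/z)&-\eps z^2\\
\Theta(1/z)&\eps z^2\end{pmatrix}.
$$
The vertices
$$
\Phi_{\vr}(m,n)=\big([E_0^{-1}\diag(z^m,1)]_0,\
[E_\infty^{-1}\diag(z^{-n},1)]_\infty\big),\qquad(m,n)\in\Z^2,
$$
form a square grid in $\mathcal T$, which we call the \emph{flat} $\Phi_{\vr}$
and identify with $\Z^2$. It is the product of the line of $\mathcal T_0$ with
ends $\pm1/\Theta(z)$ and the line of $\mathcal T_\infty$ with ends
$\pm\eps z^2/\Theta(1/z)$.

\begin{theorem}\label{th:flat}
For every $\vr$, all edges of $\Phi_{\vr}$ are good.
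\end{theorem}

Let $\mathcal S$ be the set of the eight matrices $T_y(z)$ and $sT_y(1/z)s$,
where $s=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Write
$g_{\va}$ for the frame of a regular vertex $\va$.

\begin{cor}\label{cor:flat}
Each unit square of $\Phi_{\vr}$ has at least three regular corners. If $\va$
and $\va'$ are adjacent regular vertices of $\Phi_{\vr}$, then
$g_{\va'}=g_{\va}T^{-1}$ with $T\in\mathcal S$.
\end{cor}
\begin{proof}
Two split vertices are never adjacent. They cannot be opposite corners of a
square either, because the special edges at a regular vertex are all vertical if
$\kappa=i$ and all horizontal if $\kappa=-i$. The second statement is
Proposition \ref{pro:ord} together with its image under the inversion.
\end{proof}

\subsection{Bounded orbits which are not compact--I}

Let $p\equiv1\pmod 8$ be a prime, and fix an embedding of $F$ in $\Q_p$. Assume
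that
\begin{equation}\label{eq:hyp}
\text{$t^4-1$ is a norm from $\Q(\sqrt2)$ for some power $t>1$ of $p$.}
\end{equation}
This holds for $p=t=449$, because
$$
449^4-1=240^2\,(1053^2-2\cdot449^2).
$$
Put $z_0=1/t$, choose $\nu\in\Q(\sqrt2)$ with $\nu\nu^\tau=1-z_0^4$, and define
$$
M=\begin{pmatrix}\nu&\nu\sqrt2\\1&-\sqrt2\end{pmatrix},\qquad
h_{\vr}=\big(E_0(z_0)M,\ E_\infty(z_0)M\big)\in G .
$$
Here $\Theta(1/t)$ is evaluated in $\R$, and $\Theta(t)$ in $\Q_p$.

\begin{theorem}\label{th:bounded}
For every $\vr$, the orbit $Ah_{\vr}\Gamma$ is bounded.
\end{theorem}

\begin{theorem}\label{th:noncompact}
The orbit $Ah_{\vr}\Gamma$ is not compact when all $r_k=\sqrt2$. Moreover,
continuum many distinct non-compact orbits occur as $\vr$ varies. In particular,
Conjecture \ref{conj} is false for $p=449$.
\end{theorem}

\subsection{An application to simultaneous approximation}

\begin{cor}\label{cor:dioph}
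Let $p=449$ and $\omega=240(1053+449\sqrt2)$. For every $\vr$ there is $c>0$
such that
$$
\big|\omega^2\Theta_{\vr}(1/p)^2\xi^2-p^4(\xi^\tau)^2\big|\cdot
\big|\omega^2\Theta_{\vr}(p)^2\xi^2-\eps^2(\xi^\tau)^2\big|_p\ge c
$$
for all nonzero $\xi\in\Z[\sqrt2]$. There are continuum many pairs of
transcendental numbers $u\in\R$, $v\in\Q_p$ which satisfy \eqref{eq:bad}.
\end{cor}

\section{Proofs of Main Results}

Let $\vr'=(r_1,r_2,\dots)$. From
$\Theta_{\vr}(z)=\Pi_{r_0}(z)\Theta_{\vr'}(z^2)$ we get, up to scalars,
\begin{equation}\label{eq:mahler}
E_w^{\vr}(z)=E_w^{\vr'}(z^2)\diag(\Pi_{r_0}(z),1)\qquad(w=0,\infty).
\end{equation}
In particular $D_{r_0}\Phi_{\vr'}(m,n)=\Phi_{\vr}(2m,2n)$.

\subsection{Flats with good edges--II}

\begin{lemma}\label{le:square}
If two sides of a square of $\mathcal T$ are good and meet at a regular vertex,
then all four sides are good.
\end{lemma}
\begin{proof}
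By the inversion, it is enough to treat the second horizontal side. The change
of frame along the good vertical side is invertible at $z=0$, and it takes the
direction $x\in X_\kappa$ of the first horizontal side to the direction of the
second. If the vertical side is ordinary, the result lies in $X_{\kappa'}$ by
Proposition \ref{pro:ord}. If it is special, then $\kappa=i$, and by Proposition
\ref{pro:spec} the result is a direction other than $0,\infty$ at a split
vertex. The horizontal form of that proposition shows that the side is good.
\end{proof}

\begin{lemma}\label{le:double}
The map $D_r$ takes regular vertices to regular vertices, and both halves of a
good edge are good.
\end{lemma}
\begin{proof}
Applying $\tau$, we may assume that $r=\sqrt2$, so that
$\Pi=\Pi_r=(z-\zeta)(z-\zeta^{-1})$. Let $g$ be adapted and put
$g^*=\diag(\Pi^{-1},1)g(z^2)$.

At $w\in\mu_4$ the polynomial $\Pi$ is a unit and $z\mapsto z^2$ is unramified.
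So $[g^*]_w$ is an end of the marked edge, it is standard exactly when
$[g]_{w^2}$ is, and the mark is that of $g$ at $w^2$. At $w=\zeta^{\pm1}$ the
standard vertex is the neighbour of $[g^*]_w$ whose direction is the mark of $g$
at $\pm i$. At all other places $w\ne0,\infty$ the vertex $[g^*]_w$ is standard.

\emph{The half at a split end.} Let $g$ be a split frame at $\va$. Then
$g^*\diag(\Pi,1)$ satisfies the conditions for a split frame at $D_r\va$, with
unchanged directions, except that it may be non-standard at both $i$ and $-i$. In
that case multiply it on the right by $j$. This exchanges the ends of all four
marked edges, keeps the marks $0$, and replaces each direction $f$ by $\pm1/f$.
So the half is good by Proposition \ref{pro:spec}.

\emph{The half at a regular end.} Let $g$ be a regular frame at $\va$, with
slope coordinate $c$. By the inversion we may assume that $\kappa=-i$. The
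matrix $g^*\diag(z-\zeta,\zeta z-1)$ is adapted and lies at $D_r\va$. Its slope
coordinate is
$$
e=c\cdot\frac{\zeta z-1}{z-\zeta}.
$$
At $z=1,-1,i,-i,0,\infty$ the multiplier equals
$-1,1,\eps,\eps^{-1},\zeta^{-1},\zeta$. So the marks are
$(-1,1,-i\eps,-i/\eps)$, and the halves of admissible edges have directions in
$$
\zeta^{-1}X_{-i}=\{\zeta^{-1},-\zeta,\pm i\}\qquad\text{or}\qquad
\zeta Y_{-i}=\mu_4 .
$$
Make the constant change of coordinate $c'=\zeta(e+i\eps)/(\eps e+i)$, that is,
$\eps(c'e-\zeta^3)=\zeta e-ic'$. Using \eqref{eq:eps} we find
$$
\begin{array}{c|cccccccc}
e&-1&1&-i\eps&-i/\eps&i&-i&-\zeta&\zeta^{-1}\\ \hline
c'&1&i&0&\infty&\zeta&-\zeta&\zeta^{-1}&-\zeta^{-1}
\end{array}
$$
Thus the marks become $(1,i,0,\infty)$, and the two sets of directions become
$X_i$ and $Y_i$. If $[g]_1$ is standard, this is a regular frame and we are
done.

Otherwise the new frame is non-standard at both $1$ and $-1$. In the coordinate
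$d=(c'-1)/(c'-i)$ its marks are $(0,\infty,-i,1)$. The set $Y_i$ becomes
$\{0,\infty,\pm\zeta^{-1}\}$, and $X_i$ consists of $\pm\zeta^{-1}$ and two
numbers whose product is $-i$. Change the frame by
$$
d\longmapsto\frac{i(z-1)}{(z+1)\,d}.
$$
By Lemma \ref{le:change}, this passes to the other ends of the marked edges at
$\pm1$ and keeps all four marks. It acts by $d\mapsto-i/d$ at $z=0$ and by
$d\mapsto i/d$ at $z=\infty$, so it preserves $X_i$ and $Y_i$. Returning from
$d$ to $c'$, we obtain a regular frame in which the halves are admissible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:flat}]
We show by induction on $k$ that, for all $\vr$, the edges in $[-2^k,2^k]^2$ are
good.

The identity matrix is a split frame at $(0,0)$. The horizontal directions there
are $\pm1$ and the vertical ones are $\pm\eps$, so the four edges at $(0,0)$ are
good. The frames at $(0,\pm1)$ are given by \eqref{eq:S}, with $\eta=1$ and with
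$\pm f/\eps$ in place of $f$. In them the horizontal directions are
$\beta=\pm1/\eps$, that is, $c=\zeta^{\pm3}\in X_i$. Lemma \ref{le:square} now
gives the case $k=0$.

Suppose the claim holds for $k$, and apply $D_{r_0}$ to a unit square of
$\Phi_{\vr'}$ in $[-2^k,2^k]^2$. We get a $2\times2$ block of $\Phi_{\vr}$,
whose eight outer edges are good by Lemma \ref{le:double}. Each side of the
original square has a regular end. Hence each of the four inner edges of the
block belongs to a unit square which contains a regular corner of the block, and
it is good by Lemma \ref{le:square}.
\end{proof}

\subsection{Bounded orbits which are not compact--II}

By \eqref{eq:mahler}, the element $h_{\vr}\in G$ does not change if
$(z_0,\vr,\nu)$ is replaced by $(z_0^2,\vr',\nu\Pi_{r_0}(z_0))$, and the new
$\nu$ has norm $1-z_0^8$. So, in proving Theorem \ref{th:bounded}, we may assume
that $z_0$ is as close to $0$ in $\R$, and as close to $1$ in $\Q_2$, as we
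wish, provided that the required closeness does not depend on $\vr$.

By Corollary \ref{cor:flat}, the eight vertices around a split vertex of the
flat are regular. Hence the regular vertices form a connected graph. Two
consecutive regular vertices of a row are at distance at most two, and they are
joined by a path of at most four ordinary edges.

Let $R=\Z[\zeta,1/2][z,z^{-1}]$. The matrices in $\mathcal S$, and the matrix of
\eqref{eq:S} which gives $g_{(0,1)}^{-1}$, have entries in $R$, and their
determinants are units of $R$ times $z-1$. So we may take all $g_{\va}$ in
$\GL_2(R[(z-1)^{-1}])$, and evaluate them at $z_0$.

The \emph{type} of a regular vertex $(m,n)$ is the pair
$(\kappa,\ m+n\bmod2)$. The set
$$
B=\{(0,1),(1,0),(1,1),(-1,1)\}
$$
contains one vertex of each type. Indeed, the first two have $\kappa=i$ and
$\kappa=-i$. The last two are reached from $(0,1)$ in the directions
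$\zeta^{\pm3}$, so they have different $\kappa$, by the inversion and the
formula $\kappa'=-y^{-2}$. These four vertices of $\mathcal T$, and hence their
frames, do not depend on $\vr$. For a regular vertex $\va$ of the flat, let
$\vb\in B$ have the same type, and put
$$
\gamma_{\va}=g_{\va}g_{\vb}^{-1},\qquad
\delta_{\va}=M^{-1}\gamma_{\va}(z_0)M .
$$
Let $\mathcal D$ be the group of those $\gamma\in\mathcal N$ which are fixed by
complex conjugation of the coefficients and satisfy $j\gamma^\tau j^{-1}=\gamma$.

\begin{lemma}\label{le:rational}
We have $\gamma_{\va}\in\mathcal D$ and $\delta_{\va}\in\PGL_2(\Q)$.
\end{lemma}
\begin{proof}
Each ordinary edge exchanges the ends of the marked edge at $1$. Since $\va$ and
$\vb$ have the same type, $[g_{\va}]_1=[g_{\vb}]_1$ and the two frames have the
same marks. So $\gamma_{\va}\in\mathcal N$. By Proposition \ref{pro:unique}, it
is the only element of $\mathcal N$ which takes $\vb$ to $\va$.

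Complex conjugation normalizes $\mathcal N$ and fixes the flat pointwise. The
same holds for $J=j\circ\tau$, which acts on slopes by
$f\mapsto(1-z^4)/f^\tau$. Indeed, $J$ exchanges the ends of each marked edge and
preserves the standard vertices at the other places $w\ne0,\infty$. It fixes the
vertex $(0,0)$. It also fixes each of the four ends $\pm1/\Theta(z)$ and
$\pm\eps z^2/\Theta(1/z)$, because
$$
\Theta\,\Theta^\tau=\prod_{k\ge0}(1+z^{2^{k+2}})=\frac1{1-z^4},\qquad
\eps\eps^\tau=-1 .
$$
By uniqueness, $\gamma_{\va}$ commutes with both maps, so it lies in
$\mathcal D$. Finally $j(z_0)M^\tau=\nu^\tau M$. Hence $\delta_{\va}$ is fixed
by $\tau$ as well as by complex conjugation.
\end{proof}

\begin{lemma}\label{le:integral}
If $z_0$ is close enough to $1$ in $\Q_2$, independently of $\vr$, then the
elements $\delta_{\va}$ lie in finitely many cosets $\Gamma\delta$.
\end{lemma}
\begin{proof}
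At $z=1$, every matrix of $\mathcal S$ and its adjugate are multiples of
$\left(\begin{smallmatrix}1&-1\\1&-1\end{smallmatrix}\right)$, whose square is
zero. So a product of two of these matrices is $z-1$ times an element of
$\GL_2(R)$. The element $g_{(0,1)}^{-1}\gamma_{\va}g_{(0,1)}$ is a word of even
length in $\mathcal S^{\pm1}$, so it is represented in $\GL_2(R)$. It follows
that all $\delta_{\va}$ lie in one conjugate of $\PGL_2(\Z[\zeta,1/(2p)])$ by an
element of $\GL_2(F)$. Thus they form a bounded subset of $\PGL_2(\Q_\ell)$ for
every prime $\ell\ne2,p$, and a subset of $\PGL_2(\Z_\ell)$ for almost all
$\ell$.

Now let $\ell=2$. For adjacent regular vertices,
$\gamma_{\va}^{-1}\gamma_{\va'}$ belongs to the finite set
$$
\Sigma=\mathcal D\cap
\{g_{\vb}T^{-1}g_{\vb'}^{-1}:\ \vb,\vb'\in B,\ T\in\mathcal S\},
$$
which does not depend on $\vr$. As $\gamma_{(0,1)}=1$, every $\gamma_{\va}$ is a
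product of elements of $\Sigma$. An element $\gamma\in\mathcal D$ fixes both
ends of the marked edge at $1$. So it has a representative over $\Q(\sqrt2)(z)$
which is defined at $z=1$, with
$$
\gamma(1)=\begin{pmatrix}\chi&0\\ *&1\end{pmatrix},\qquad\chi\ne0 .
$$
Conjugation by $j$ exchanges the diagonal entries, so $\chi\chi^\tau=1$. There
is only one prime of $\Q(\sqrt2)$ above $2$, and hence $\chi$ is a $2$-adic
unit. Therefore the finitely many matrices $\gamma(1)$, $\gamma\in\Sigma$, lie
in a conjugate of $\GL_2(\Z_2[\sqrt2])$ by a diagonal matrix. This group is
compact and open. If $z_0$ is close enough to $1$, it contains $\gamma(z_0)$ for
all $\gamma\in\Sigma$, and so it contains a representative of every
$\gamma_{\va}(z_0)$.

The $\delta_{\va}$ thus form a relatively compact subset of the restricted
product of the groups $\PGL_2(\Q_\ell)$, $\ell\ne p$. They meet only finitely
many cosets of the open subgroup $\prod_{\ell\ne p}\PGL_2(\Z_\ell)$, whose
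intersection with $\PGL_2(\Q)$ is $\Gamma$.
\end{proof}

\begin{lemma}\label{le:padic}
For every regular vertex $\va=(m,n)$,
$$
\diag(z_0^n,1)\,E_\infty(z_0)\,g_{\va}(z_0)\in\PGL_2(\Z_p).
$$
\end{lemma}
\begin{proof}
By the definition of the flat, the matrix $U=z^k\diag(z^n,1)E_\infty g_{\va}$
lies in $\GL_2(F[[z^{-1}]])$ for a suitable integer $k$. Each of its factors is
invertible over the ring $\Z_p[[z^{-1}]][z]$, in which $2$, $\eps$, $z$, $z-1$
and $\Theta(1/z)$ are units. Hence $U\in\GL_2(\Z_p[[z^{-1}]])$. Now substitute
$z^{-1}=t$.
\end{proof}

\begin{lemma}\label{le:real}
If $z_0$ is small enough in $\R$, independently of $\vr$, there are numbers
$\sigma_{\va}>0$, indexed by the regular vertices of the flat, such that:
\begin{enumerate}
\item the elements $\diag(\sigma_{\va},1)E_0(z_0)g_{\va}(z_0)$ lie in a compact
subset of $\PGL_2(\C)$;
\item if $\va'$ is the next regular vertex to the right of $\va$, then
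$2\le\sigma_{\va'}/\sigma_{\va}\le z_0^{-3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\varphi_{\va}^\pm=g_{\va}^{-1}(\pm1/\Theta)$. These functions are
meromorphic in the unit disc. Their values $x_{\va}^\pm$ at $z=0$ are the
directions of the two horizontal edges of the flat at $\va$, so they are
distinct elements of $\mu_8$. Let $\Delta_{\va}^\pm$ be the closed disc of
radius $1/4$ about $x_{\va}^\pm$.

Let $W_{\va}=g_{\va}^{-1}g_{\va'}$, scaled to be holomorphic and nonzero at $0$.
It is a product of at most four matrices from $\mathcal S^{-1}$, so it can be
taken from a finite set independent of $\vr$. By Lemma \ref{le:change},
$\det W_{\va}$ has order one or two at $0$, and $W_{\va}(0)$ has image
$x_{\va}^+$ and kernel $x_{\va'}^-\notin\Delta_{\va'}^+$. So there is an
absolute constant $\rho\in(0,1)$ such that $W_{\va}(z)$ maps $\Delta_{\va'}^+$
into $\Delta_{\va}^+$ whenever $|z|<\rho$.

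Let $\va=\va_0,\va_1,\dots$ be the successive regular vertices of the row, going
to the right. The functions
$$
W_{\va_0}(z)\cdots W_{\va_{N-1}}(z)\,x_{\va_N}^+
$$
are holomorphic for $|z|<\rho$, with values in $\Delta_{\va}^+$. Replacing
$x_{\va_N}^+$ by $\varphi_{\va_N}^+$ gives $\varphi_{\va}^+$. Each factor
$W_{\va_k}$ increases the order of contact at $0$ of two power series with
constant term $x_{\va_{k+1}}^+$. So the $N$-th function agrees with
$\varphi_{\va}^+$ to order at least $N$. By Montel's theorem,
$\varphi_{\va}^+(z)\in\Delta_{\va}^+$ for $|z|<\rho$. Going to the left, we get
in the same way $\varphi_{\va}^-(z)\in\Delta_{\va}^-$, after decreasing $\rho$
if necessary.

Let $z_0<\rho$. The rows of $E_0(z_0)g_{\va}(z_0)$ vanish on the lines
$\varphi_{\va}^\pm(z_0)$. So, up to a scalar,
$$
E_0(z_0)g_{\va}(z_0)=\diag(1,\lambda_{\va})\,C_{\va},\qquad
C_{\va}=\begin{pmatrix}1&-\varphi_{\va}^+(z_0)\\
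1&-\varphi_{\va}^-(z_0)\end{pmatrix},
$$
with $\lambda_{\va}\in\C^\times$. The $C_{\va}$ lie in a fixed compact subset of
$\GL_2(\C)$, so (1) holds with $\sigma_{\va}=|\lambda_{\va}|$. Moreover
$$
C_{\va}W_{\va}(z_0)=\diag(\alpha_1,\alpha_2)\,C_{\va'},\qquad
\lambda_{\va'}/\lambda_{\va}=\alpha_2/\alpha_1 .
$$
The image $x_{\va}^+$ of $W_{\va}(0)$ is at distance at least $1/2$ from
$\varphi_{\va}^-(z_0)$. Comparing second rows, we get $|\alpha_2|\asymp1$ for
small $z_0$. Comparing determinants, we get $|\alpha_1\alpha_2|\asymp z_0$ or
$z_0^2$. The implied constants are absolute, and (2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounded}]
We may assume that Lemmas \ref{le:integral} and \ref{le:real} apply. For a
regular vertex $\va=(m,n)$ put
$d_{\va}=(\diag(\sigma_{\va},1),\diag(z_0^n,1))\in A$. Since
$M\delta_{\va}=g_{\va}(z_0)g_{\vb}(z_0)^{-1}M$ with $\vb\in B$, Lemmas
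\ref{le:padic} and \ref{le:real} show that the elements
$d_{\va}h_{\vr}\delta_{\va}$ lie in a compact subset of
$\PGL_2(\C)\times\PGL_2(\Q_p)$. By Lemma \ref{le:rational} they lie in the
closed subgroup $G$. By Lemma \ref{le:integral}, the points
$d_{\va}h_{\vr}\Gamma$ therefore form a bounded subset of $G/\Gamma$.

Along each row $n$, the numbers $\log\sigma_{\va}$ run from $-\infty$ to
$+\infty$ with uniformly bounded gaps. Also $z_0^{\Z}$ is cocompact in
$\Q_p^\times$. So $A$ is the product of a compact set and the set of all
$d_{\va}$, and the whole orbit is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:noncompact}]
The line $\ker L_1$ has slope $M^{-1}(1/\Theta_{\vr}(1/t))$. By Lemma
\ref{le:forms}, the orbit is not compact if $\Theta_{\vr}(1/t)$ is
transcendental.

Suppose that two sequences first differ at the index $k$. The logarithms of the
two values of $\Theta(1/t)$ then differ by at least
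$2t^{-2^k}-4\sum_{l>k}t^{-2^l}>0$. So $\vr\mapsto\Theta_{\vr}(1/t)$ is
injective, and all but countably many of its values are transcendental. An orbit
determines $\ker L_1$ up to the countable group $\Gamma$, so we get continuum
many non-compact orbits.

Now let all $r_k=\sqrt2$, so that $\Theta(z)=\Pi_{\sqrt2}(z)\Theta(z^2)$. If
$\Theta$ were rational, its orders at $\zeta$ and $-\zeta$ would differ by one.
One of these orders would be nonzero, and it would be shared by all iterated
square roots of that point, which is impossible. We use Mahler's theorem
\cite[Chapter 1]{Nis} in the following form. Let a non-rational power series
over a number field converge in the unit disc and satisfy
$\Theta(z)=\Pi(z)\Theta(z^2)$, where $\Pi$ is a polynomial without zeros in the
open disc. Then its value at every algebraic point with $0<|z|<1$ is
transcendental. Hence $\Theta(1/t)$ is transcendental.
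\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dioph}]
Take $t=p$ and $\nu=\omega/p^2$. For $\xi=b+a\sqrt2$, the matrix $M$ sends
$(b,a)$ to $(\nu\xi,\xi^\tau)$. So the displayed product is a constant multiple
of $|L_1L_2|\cdot|L_3L_4|_p$, and the inequality follows from Theorem
\ref{th:bounded} and Lemma \ref{le:forms}.

The map $\vr\mapsto\Theta_{\vr}(p)\in\Z_p$ is also injective, because a first
difference at the index $k$ is visible modulo $p^{2^{k+1}}$. So, for all but
countably many $\vr$, the slopes $u$ of $\ker L_1$ and $v$ of $\ker L_3$ are
both transcendental, and different $\vr$ give different pairs. The forms $L_1$
and $L_3$ are constant multiples of $au-b$ and $av-b$. On integer pairs we have
$|L_2|\ll\max(|a|,|b|)$ and $|L_4|_p\ll1$. This gives \eqref{eq:bad}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ANL} F. Adiceam, E. Nesharim and F. Lunnon, \emph{On the $t$-adic
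Littlewood conjecture}, Duke Math. J. 170 (2021), 2371--2419.

\bibitem{AGVY} M. Aka, A. Gorodnik, P. Vishe and Y. Yifrach, \emph{The fully
inhomogeneous $p$-adic Littlewood conjecture}, arXiv:2609.26137.

\bibitem{Bac} R. Bacher, \emph{La suite de Thue--Morse et la cat\'egorie Rec},
C. R. Math. Acad. Sci. Paris 342 (2006), 161--164.

\bibitem{Bad} D. Badziahin, \emph{Continued fractions of certain Mahler
functions}, Acta Arith. 188 (2019), 53--81.

\bibitem{BBEK} D. Badziahin, Y. Bugeaud, M. Einsiedler and D. Kleinbock,
\emph{On the complexity of a putative counterexample to the $p$-adic Littlewood
conjecture}, Compos. Math. 151 (2015), 1647--1662.

\bibitem{BM} Y. Bugeaud and B. de Mathan, \emph{Simultaneous multiplicative
rational approximation to a real and a $p$-adic numbers}, J. Number Theory 279
(2026), 564--578.

\bibitem{CS} J. W. S. Cassels and H. P. F. Swinnerton-Dyer, \emph{On the product
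of three homogeneous linear forms and indefinite ternary quadratic forms},
Philos. Trans. Roy. Soc. London Ser. A 248 (1955), 73--96.

\bibitem{EKL} M. Einsiedler, A. Katok and E. Lindenstrauss, \emph{Invariant
measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math.
164 (2006), 513--560.

\bibitem{EK} M. Einsiedler and D. Kleinbock, \emph{Measure rigidity and $p$-adic
Littlewood-type problems}, Compos. Math. 143 (2007), 689--702.

\bibitem{HS} Q. Huang and R. Shi, \emph{Bounded diagonal orbits in homogeneous
spaces over function fields}, preprint, 2025.

\bibitem{Inh} \emph{Inhomogeneous bounded orbits of diagonal groups}, preprint,
arXiv:2612.46066.

\bibitem{LS} L. Lai and J. Sprang, \emph{On the $P(t)$-adic Littlewood
conjecture in odd characteristics}, arXiv:2606.00633.

\bibitem{Lin} E. Lindenstrauss, \emph{Invariant measures and arithmetic quantum
unique ergodicity}, Ann. of Math. 163 (2006), 165--219.

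\bibitem{Mar} G. Margulis, \emph{Problems and conjectures in rigidity theory},
in: Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 161--174.

\bibitem{MT} B. de Mathan and O. Teuli\'e, \emph{Probl\`emes diophantiens
simultan\'es}, Monatsh. Math. 143 (2004), 229--245.

\bibitem{Mau} F. Maucourant, \emph{A nonhomogeneous orbit closure of a diagonal
subgroup}, Ann. of Math. 171 (2010), 557--570.

\bibitem{Nis} K. Nishioka, \emph{Mahler Functions and Transcendence}, Lecture
Notes in Math. 1631, Springer, 1996.

\bibitem{PS} A. J. van der Poorten and J. Shallit, \emph{Folded continued
fractions}, J. Number Theory 40 (1992), 237--250.

\bibitem{Ser} J.-P. Serre, \emph{Trees}, Springer, 1980.

\bibitem{Sha} U. Shapira, \emph{A solution to a problem of Cassels and
Diophantine properties of cubic numbers}, Ann. of Math. 173 (2011), 543--557.

\end{thebibliography}

\end{document}
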